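# Noncoherence of aspherical complex surfaces with positive Euler characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be an aspherical complex surface with positive Euler characteristic, either compact Kähler or quasi-projective. Assuming that some finite cover of $Y$ has positive first Betti number, we prove that $\pi_1(Y)$ is noncoherent. This covers the toroidal compactifications studied by Py, the corresponding nonuniform lattices of ${\rm PU}(2,1)$ themselves, and all Kodaira fibrations. The main step is to show that the surface-by-free groups defined by large powers of independent pseudo-Anosov classes are virtually special.

## 1. Introduction

Coherence of a group means that all of its finitely generated subgroups admit finite presentations. Surface groups and $3$-manifold groups have this property, while $F_2\times F_2$ does not. Kapovich [Ka2] conjectured that it fails for lattices in semisimple Lie groups, apart from groups locally isomorphic to ${\rm SL}_2(\mathbb R)$ or ${\rm SL}_2(\mathbb C)$. He proved this for the cocompact lattices of ${\rm PU}(2,1)$ whose virtual first Betti number ${\rm vb}_1$ is positive.

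Now let $\Gamma<{\rm PU}(2,1)$ be a torsion-free nonuniform lattice whose parabolic elements are unipotent. Adding an elliptic curve at each cusp of $\mathbb H^2_{\mathbb C}/\Gamma$ produces a compact Kähler surface $X_\Gamma$, whose fundamental group is the *filling* $\overline\Gamma$. Py [Py] proved that if $b_1(\Gamma)>0$, then $\overline{\Gamma_1}$ is noncoherent for every finite index normal subgroup $\Gamma_1$ avoiding a certain finite set of parabolic elements. For these subgroups $X_{\Gamma_1}$ is aspherical, by work of Hummel and Schroeder [HS].

Friedl and Vidussi [FV1] extended Py's theorem to compact aspherical Kähler surfaces with $b_1>0$, with two exceptions. Groups which are virtually the product of $\mathbb Z^2$ and a surface group are coherent. Surfaces finitely covered by a Kodaira fibration of virtual Albanese dimension one were left undecided.

We settle the undecided case and also remove the compactness assumption. We write $e$ for the Euler characteristic.

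**Main Theorem.** *Let $Y$ be a connected complex surface which is compact Kähler, or smooth and quasi-projective. Assume that $Y$ is aspherical, that $e(Y)>0$ and that ${\rm vb}_1(\pi_1(Y))>0$. Then $\pi_1(Y)$ has a finitely generated subgroup which is not of type ${\rm FP}_2$ over $\mathbb Q$. In particular $\pi_1(Y)$ is not coherent.*

**Corollary 1.**

1. *Every lattice $\Gamma<{\rm PU}(2,1)$ with ${\rm vb}_1(\Gamma)>0$, uniform or not, is noncoherent. If $b_1(\Gamma)>0$ and $X_\Gamma$ is defined and aspherical, then $\overline\Gamma$ is noncoherent too.*
2. *Every nonuniform arithmetic lattice of ${\rm PU}(n,1)$, $n\ge2$, is noncoherent.*
3. *The fundamental group of a compact aspherical Kähler surface with ${\rm vb}_1>0$ is coherent if and only if it is virtually the product of $\mathbb Z^2$ and a closed surface group.*

The first item contains the theorems of Kapovich and Py quoted above. The third shows that the hypothesis $e(Y)>0$ is needed.

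The main new ingredient concerns mapping class groups. Let $S$ be a closed oriented surface of genus at least $2$. Write ${\rm Aut}^+(\pi_1(S))$ for the group of orientation preserving automorphisms of $\pi_1(S)$, and $p:{\rm Aut}^+(\pi_1(S))\to{\rm Mod}(S)$ for the natural map. Two pseudo-Anosov classes are *independent* if they have no invariant lamination in common.

**Theorem 2.** *Let $\varphi_1,\dots,\varphi_r\in{\rm Mod}(S)$ be pairwise independent pseudo-Anosov classes. There is $m\geq1$ such that, for every sufficiently large multiple $n$ of $m$, the group $p^{-1}(\langle\varphi_1^n,\dots,\varphi_r^n\rangle)$ is hyperbolic and virtually special.*

Hyperbolicity is due to Mosher [Mo]. Mj [Mj] asked whether hyperbolic surface-by-free groups are virtually special. He proved it for monodromies preserving a tight tree of homologous curves with large subsurface projections. Theorem 2 needs no hypothesis of this kind, and so it applies inside every non-elementary monodromy group. This leads to:

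**Theorem 3.** *Let $F$ be a closed or punctured oriented surface with $e(F)<0$, and let $1\to\pi_1(F)\to E\to\Lambda\to1$ be an extension whose outer action is induced by homeomorphisms of $F$. If $\Lambda$ contains a non-Abelian free group, then $E$ has a finitely generated subgroup $H$ with $\dim H_2(H,\mathbb Q)=\infty$.*

For surface bundles over surfaces this answers a question of Hillman. Noncoherence was known when the fiber has a virtually invariant cohomology class [KW, FV2], and in some further cases [LP]. The noncoherence assertions of Theorem 3 and of the compact case of the Main Theorem were announced in a 2020 preprint of Kropholler, Vidussi and Walsh [KVW]. We believe that this preprint was later withdrawn, although we could not confirm it, and we know of no published proof. We do not use it. Theorem 2 and the application to noncompact surfaces go beyond that announcement.

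The noncompact case of the Main Theorem, and hence Corollary 1 for the nonuniform lattices themselves, uses one result from a recent preprint of Liu [Liu]. Everything else rests on published results.

We prove Theorem 2 by constructing a single quasiconvex wall. That one wall suffices follows the reductions of Manning, Mj and Sageev [Mj, Appendix] and of Groves and Manning [GM]. The pieces of the wall come from cutting a finite cover of $S$ along disjoint lifts of a curve and of its image under the monodromy. For bundles over the circle, this idea appears in work of Cooper, Long and Reid [CLR], Masters [Ma] and Dufour [Du]. Our contribution is a choice of cover (Proposition 9) which allows pieces built for different monodromies to be glued along a common curve.

Section 2 collects the tools concerning surface-by-free groups. Section 3 derives all the other statements from Theorem 2, which is proved in Sections 4 and 5.

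## 2. Surface-by-free groups after Mosher, Mitra, Groves and Manning

Fix a hyperbolic metric on $S$. Put $K=\pi_1(S)$, viewed as the group of inner automorphisms in ${\rm Aut}^+(K)$. The latter group acts on the circle $\mathbb S=\partial\mathbb H^2$, hence on the set of geodesics of $\mathbb H^2$.

A subgroup $W$ of a finitely generated group has *codimension one* if there is a $W$-invariant subset $A$ of the group such that:

- the edges of the Cayley graph leaving $A$ form finitely many $W$-orbits;
- neither $A$ nor its complement lies in a bounded neighborhood of $W$.

We will use the following results.

1. After replacing the $\varphi_i$ by any sufficiently large powers, they freely generate a group $\Phi$ such that $p^{-1}(\Phi')$ is hyperbolic for every finitely generated $\Phi'\le\Phi$ [Mo, FM]. We set $G=p^{-1}(\Phi)$ and $\overline G=G\cup\partial G$.
2. The inclusion $K\to G$ extends to a continuous map $\iota:K\cup\mathbb S\to\overline G$, which is $G$-equivariant on $\mathbb S$ [Mi].
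3. Finitely generated subgroups of infinite index in $K$ are quasiconvex in each of the groups $p^{-1}(\Phi')$ [DKL, Theorem 1.3].
4. If $A<K$ is finitely generated, any compact subset of $\mathbb H^2/A$ embeds in $\mathbb H^2/K'$ for some finite index subgroup $K'<K$ containing $A$ [Sc].
5. A hyperbolic group with a quasiconvex codimension one subgroup acts cocompactly on a ${\rm CAT}(0)$ cube complex, with unbounded orbits and quasiconvex hyperplane stabilizers [Sa1, Sa2]. The cell stabilizers are then quasiconvex [GM, Theorem A].
6. A hyperbolic group acting cocompactly on a ${\rm CAT}(0)$ cube complex with quasiconvex, virtually special cell stabilizers is virtually special [GM, Theorem D]. This builds on the theorems of Agol and Wise.

**Proposition 4.** *Let $\Phi'\le\Phi$ be finitely generated. If $G'=p^{-1}(\Phi')$ has a quasiconvex codimension one subgroup, then $G'$ is virtually special.*

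*Proof.* By items 5 and 6, it suffices to show that every quasiconvex subgroup $P$ of infinite index in $G'$ is virtually special. The limit set of $P$ is a proper subset of $\partial G'$, whereas the normal subgroup $K$ has full limit set. So $P\cap K$ has infinite index in $K$.

The group $P$ is finitely presented, and it acts on a Cayley tree of $\Phi'$ with all stabilizers equal to $P\cap K$. By Dunwoody's resolution [DD, VI.4.4], it acts cocompactly on a tree whose vertex and edge stabilizers are finitely generated subgroups of $P\cap K$. These stabilizers are free, and they are quasiconvex by item 3. Item 6 applies. $\Box$

Taking further powers, we assume that each $\varphi_i$ fixes a regular point of its foliations and the four half-leaves issuing from it. Let $f_i\in G$ be a lift fixing a point above it. The elements $f_i^{\pm1}$ will be called *directions*. We generate $G$ by the directions and a finite generating set of $K$.

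A direction $d$ has exactly four fixed points on $\mathbb S$. Let $a_d$ be the geodesic joining the two attracting ones. It is a non-boundary leaf of the lift $\lambda_d$ of the attracting lamination of $p(d)$. The following facts are classical [CB].

- **(P1)** The geodesics $a_d$ and $a_{d^{-1}}$ cross. On each open arc bounded by $a_{d^{-1}}$, the maps $d^n$ converge locally uniformly to the endpoint of $a_d$ lying in that arc.
- **(P2)** Distinct $K$-translates of $a_d$ are disjoint and have no common endpoint.
- **(P3)** A point of $\mathbb S$ which is not the endpoint of a leaf of $\lambda_d$ lies in arbitrarily small open arcs bounded by $K$-translates of $a_d$.
- **(P4)** The image of $a_d$ in $S$ crosses each closed geodesic infinitely many times.

The last two hold because the lamination is minimal and its complementary regions are ideal polygons. Let $Z_d\subset\partial G$ be the image under $\iota$ of the set of endpoints of leaves of $\lambda_d$.

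**Lemma 5.** *The sets $Z_d$ are pairwise disjoint, and they contain no fixed point of a nontrivial element of $K$.*

*Proof.* Rays with the same endpoint are at finite Hausdorff distance, and so are their projections to $\Phi$. It is therefore enough to show that each point of $Z_d$ is the endpoint of a quasigeodesic ray projecting to $(p(d)^k)_{k\geq0}$.

The group $K\langle d\rangle$ acts on the universal cover $\widetilde S$, equipped with the singular flat metric of $p(d)$. An endpoint $\xi$ of a leaf of $\lambda_d$ is the end of a half-leaf $\gamma$ of the foliation expanded by $d$. Fix a compact set $\Delta\subset\widetilde S$ whose $K$-translates cover $\widetilde S$. For $y\in\gamma$ and $k\ge0$, choose $x_k(y)\in d^kK$ with $x_k(y)^{-1}y\in\Delta$.

The element $x_k(y)^{-1}x_{k+1}(y)$ lies in $Kd$ and takes a point of $\Delta$ into $\Delta$. It thus belongs to a fixed finite set. Since $p(x_k(y))=p(d)^k$, the sequences $(x_k(y))_k$ are uniform quasigeodesic rays. They all have the same endpoint $z$, because $d^{-k}y$ and $d^{-k}y'$ approach each other for $y,y'\in\gamma$.

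As $y\to\xi$ we have $x_0(y)\to\iota(\xi)$. If $\iota(\xi)\neq z$, these rays would all meet a fixed ball of $G$. Projecting to $\Phi$ shows that they would do so at bounded times $k$, so $x_0(y)$ would stay bounded, a contradiction. Hence $\iota(\xi)=z$. $\Box$

## 3. Coherence and fibrations over Riemann surfaces

Throughout this section we assume Theorem 2. The next lemma is due to Kropholler and Walsh [KW]; see also [FV2]. We include its short proof.

**Lemma 6.** *Let $E$ be an extension of a non-Abelian free group by the fundamental group $N$ of a closed or punctured oriented surface with $e<0$. If a homomorphism $\alpha:E\to\mathbb Z$ is nonzero on $N$, then $E$ has a finitely generated subgroup $H$ with $\dim H_2(H,\mathbb Q)=\infty$.*

*Proof.* Lift two free generators to $t_1,t_2\in E$ and put $M_i=N\rtimes\langle t_i\rangle$. Then $M_1*_NM_2\le E$. Define $q:M_1*_NM_2\to\mathbb Z$ by $q(N)=0$ and $q(t_i)=1$.

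Having finitely generated kernel is an open condition on rational rays of characters [BNS]. So for large $k$, the kernel $P_i$ of $\alpha+kq$ on $M_i$ is finitely generated. Both $P_1$ and $P_2$ meet $N$ in $L=\ker(\alpha|_N)$, so they generate $H=P_1*_LP_2$. The group $L$ is free of infinite rank, and the exact sequence
$$H_2(H,\mathbb Q)\to H_1(L,\mathbb Q)\to H_1(P_1,\mathbb Q)\oplus H_1(P_2,\mathbb Q)$$
gives the result. $\Box$

*Proof of Theorem 3.* We may assume that $\Lambda$ is free of rank $2$ and preserves the orientation. We fix a splitting of the extension. By Lemma 6, it suffices to find a subgroup $E'\le E$ such that $E'\cap\pi_1(F)$ has finite index in $\pi_1(F)$, the image of $E'$ in $\Lambda$ is non-Abelian, and some homomorphism $E'\to\mathbb Z$ is nonzero on $E'\cap\pi_1(F)$.

Suppose first that $F$ is closed. If $\Lambda\to{\rm Mod}(F)$ is not injective, then $E$ contains $\pi_1(F)\times F_2$, which we take for $E'$. Otherwise $E=p^{-1}(\Lambda)$, and by [Iv] there are two cases.

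- *The group $\Lambda$ preserves a multicurve.* Take a characteristic finite cover $F'$ in which some component lifts to a nonseparating curve. A finite index subgroup $\Lambda'<\Lambda$ fixes the class in $H^1(F',\mathbb Z)$ dual to this lift. That class extends to $E'=\pi_1(F')\rtimes\Lambda'$.
- *The group $\Lambda$ contains two independent pseudo-Anosov classes.* Theorem 2 gives a virtually special hyperbolic subgroup $\pi_1(F)\rtimes F_2$ of $E$. By [HW], a finite index subgroup $E'$ of it retracts onto an infinite cyclic subgroup of $\pi_1(F)$.

If $F$ has punctures, choose a characteristic finite cover $F'$ whose compactification $\overline{F'}$ has genus at least $2$. Since the action preserves peripheral classes, $\pi_1(F')\rtimes\Lambda$ surjects onto $\pi_1(\overline{F'})\rtimes\Lambda$. We take the preimage of the subgroup provided by the closed case. $\Box$

We now consider a surface $Y$ as in the Main Theorem, and we use the following alternative. Let $\chi:\pi_1(Y)\to\mathbb Z$ be an epimorphism whose kernel is not finitely generated. Then there is a surjective holomorphic map $\rho:Y\to\Sigma$ onto a curve, with connected general fiber $F$, such that the multiplicities of the fibers make $\Sigma$ a hyperbolic orbifold. For compact $Y$ this is Delzant's theorem [De]. For quasi-projective $Y$ it is [Liu, Theorem B], and $\rho$ is algebraic.

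In both cases $\rho$ is a fiber bundle outside a finite subset of $\Sigma$. With $\Lambda=\pi_1^{orb}(\Sigma)$, the sequence $\pi_1(F)\to\pi_1(Y)\to\Lambda\to1$ is exact. In particular, the kernel $N$ of $\pi_1(Y)\to\Lambda$ is finitely generated. The next proposition takes the place of the Poincaré duality argument used in [Ka1, Py].

**Proposition 7.** *If $N$ is of type ${\rm FP}_2$ over $\mathbb Q$, then $\pi_1(F)\to N$ is an isomorphism.*

*Proof.* Lift $\rho$ to a map from the universal cover $\widetilde Y$ to the orbifold universal cover $\mathbb D$ of $\Sigma$. Denote by $\widetilde Y_B$ the preimage of a subset $B\subset\mathbb D$. Outside a closed discrete $\Lambda$-invariant set $\mathcal S$, this map is a fiber bundle. Its fiber $\widetilde F$ is the connected cover of $F$ with deck group $N$.

Choose a $\Lambda$-invariant family of small disjoint closed discs $D_s$ centered at the points $s\in\mathcal S$. Choose a properly embedded tree $T$ meeting each $D_s$ in a single boundary point $x_s$, such that $\mathbb D$ deformation retracts onto $T\cup\bigcup D_s$. The retraction lifts, and $\widetilde Y_T$ is homotopy equivalent to $\widetilde F$. Since $\widetilde Y$ is contractible, excision gives isomorphisms of $\mathbb QN$-modules
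$$H_1(\widetilde F,\mathbb Q)\simeq H_2(\widetilde Y,\widetilde Y_T;\mathbb Q)\simeq\bigoplus_{s\in\mathcal S}H_2(\widetilde Y_{D_s},\widetilde Y_{x_s};\mathbb Q).$$

The left side is finitely generated, because $N$ is ${\rm FP}_2$ over $\mathbb Q$ and $F$ has finite type. So only finitely many summands are nonzero. But the vanishing of a summand depends only on the $\Lambda$-orbit of $s$, and these orbits are infinite. Hence $H_1(\widetilde F,\mathbb Q)=0$, and the oriented surface $\widetilde F$ is simply connected. $\Box$

*Proof of the Main Theorem.* After passing to a finite cover, there is an epimorphism $\chi:\pi_1(Y)\to\mathbb Z$.

Suppose that $\ker\chi$ is finitely generated. Let $r_j$ be the rank over $\mathbb Q[t^{\pm1}]$ of the $j$-th rational homology of the associated cyclic cover. Then $r_0=r_1=r_4=0$, so $r_2-r_3=e(Y)>0$. Thus $H_2(\ker\chi,\mathbb Q)$ is infinite dimensional, and $\ker\chi$ is the required subgroup.

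Otherwise we have a fibration $\rho$ as above. If $N$ is not ${\rm FP}_2$ over $\mathbb Q$, we are done. If it is, then $N\simeq\pi_1(F)$ by Proposition 7, and the outer action of $\Lambda$ is induced by the monodromy of $\rho$. The Euler characteristics of these groups satisfy $e(Y)=e(N)e(\Lambda)$, with $e(\Lambda)<0$. So $e(F)<0$ and Theorem 3 applies. $\Box$

*Proof of Corollary 1.* A torsion-free finite volume quotient of $\mathbb H^2_{\mathbb C}$ is quasi-projective [Mok], and its Euler characteristic is positive by the Gauss–Bonnet formula. Adding the elliptic curves changes neither $e$ nor $b_1$. This proves the first item.

A nonuniform arithmetic lattice of ${\rm PU}(n,1)$ is defined by an isotropic Hermitian form over an imaginary quadratic field. Restricting the form to an isotropic subspace of signature $(2,1)$ shows that it contains a copy of a lattice of the same kind in ${\rm PU}(2,1)$. The latter has ${\rm vb}_1>0$ by [Sh], which proves the second item.

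For the third, the Enriques–Kodaira classification gives $e\geq0$ for an aspherical Kähler surface. If $e=0$, the group is virtually the product of $\mathbb Z^2$ and a surface group, and such groups are coherent; see the proof of [FV1, Theorem 3.3]. If $e>0$, the Main Theorem applies. $\Box$

## 4. Ping-pong and Scott's theorem

We return to the notation of Section 2. Let $\ell\subset\mathbb H^2$ be a lift of a simple closed geodesic, and let $C$ be its stabilizer in $K$. Then $C$ is also its stabilizer in $G$. Indeed, an element preserving $\ell$ normalizes $C$, so it has a nontrivial power in $C$, and $\Phi$ is torsion-free.

The group $C$ acts properly and cocompactly on
$$O=\mathbb S\setminus\partial\ell\qquad\text{and on}\qquad\Omega=\overline G\setminus\iota(\partial\ell).$$
A *$d$-arc* is an open arc bounded by a $K$-translate of $a_d$ whose closure lies in $O$. Let $L_d$ be the set of points of $O$ lying in no $d$-arc. It is closed in $O$ and $C$-invariant, and $\iota(L_d)\subset Z_d$ by (P3). By Lemma 5 and cocompactness, the sets $\iota(L_d)$ are pairwise disjoint closed subsets of $\Omega$.

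Fix $b\in K$ whose axis crosses $\ell$. Choose a bounded neighborhood $B$ of $\langle b\rangle$ in $K$, large enough that $sC$ meets $B$ whenever $s\in K$ and $s\ell$ passes within distance $1$ of the axis of $b$. The closure $\overline B\subset\overline G$ is a compact subset of $\Omega$, and it misses every $Z_d$ by Lemma 5.

We can therefore choose pairwise disjoint, $C$-invariant neighborhoods $V_d$ of the sets $\iota(L_d)$ which are closed in $\Omega$ and disjoint from $\overline B$. They are then disjoint from $C$. Put $V=\bigcup_dV_d$.

**Lemma 8.**

1. *There is $\delta>0$ such that, for $d\ne d'$, every geodesic from $V_d\cap G$ to $V_{d'}\cap G$ passes within distance $\delta$ of $C$.*
2. *There are $C$-invariant open sets $U_d$, with $L_d\subset U_d\subset O$, such that for all $g\in G$ and all directions $d,d'$, possibly equal,*
$$g\,\partial\ell\subset U_d\ \text{ and }\ g^{-1}\partial\ell\subset U_{d'}\quad\Longrightarrow\quad g(\overline G\setminus V_{d'})\subset V_d.$$

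*Proof.* Suppose that $x_k\in V_d$ and $y_k\in V_{d'}$ are joined by geodesics missing the $k$-neighborhood of $C$. Translating by $C$ and extracting, we may assume that $x_k\to x\in V_d$. Then $y_k\to x$ too, so $x\in V_{d'}$. This contradiction proves the first item.

For the second, take $C$-invariant neighborhoods $N_d^k$ of $\iota(L_d)$, closed in $\Omega$ and decreasing to $\iota(L_d)$. Put $U_d^k=O\cap\iota^{-1}({\rm int}\,N^k_d)$. Suppose that for each $k$ some $g_k$ violates the implication for the sets $U^k_d$. After extraction, $d$ and $d'$ do not depend on $k$. The implication depends only on the double coset $Cg_kC$, so we take $g_k$ of minimal length in it.

No element $g$ occurs infinitely often. Otherwise the fixed points of $gCg^{-1}<K$ would lie in $\iota(L_d)$, contradicting Lemma 5. So we may assume that $g_k\to z$ and $g_k^{-1}\to z'$ in $\partial G$. By minimality, $1$ is a nearest point of $C$ to both $g_k$ and $g_k^{-1}$. Hence $z,z'\in\Omega$.

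By hyperbolicity, $g_k$ converges to $z$ uniformly on compact subsets of $\overline G\setminus\{z'\}$. In particular the sets $g_k\iota(\partial\ell)\subset N_d^k$ converge to $z$, so $z\in\iota(L_d)$. Likewise $z'\in\iota(L_{d'})$. Thus $V_d$ and $V_{d'}$ are neighborhoods of $z$ and $z'$, and $g_k(\overline G\setminus V_{d'})\subset V_d$ for large $k$. This is a contradiction. $\Box$

The sets $U_d$ are now fixed; they do not depend on the exponent $n$. We next build a cover in which everything visible from a lift of the curve lies in these sets.

**Proposition 9.** *Let $f$ be one of the $f_i$. For all large $n$ there are $g\in Kf^n$ and a finite index subgroup $K'<K$ containing $C$ and $gCg^{-1}$, with the following properties.*

1. *Distinct geodesics of $\mathcal L=K'\ell\cup K'g\ell$ are disjoint.*
2. *If $\mu\in\mathcal L\setminus\{\ell\}$ is not separated from $\ell$ by a member of $\mathcal L$, then $\partial\mu\subset U_f$.*
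3. *If $\mu\in\mathcal L\setminus\{g\ell\}$ is not separated from $g\ell$ by a member of $\mathcal L$, then $\partial\mu\subset gU_{f^{-1}}$.*

*Proof.* The set $O\setminus U_f$ is compact modulo $C$, so it is covered by a nonempty finite family of $C$-orbits of $f$-arcs. By (P2), two $f$-arcs are nested or have disjoint closures. Keeping only the maximal arcs of the family, we get $f$-arcs $I_1,\dots,I_M$ whose $C$-translates cover $O\setminus U_f$ and have pairwise disjoint closures. In the same way we get $f^{-1}$-arcs $J_{M+1},\dots,J_{M'}$ for $O\setminus U_{f^{-1}}$.

*Choice of elements.* For $j\le M$, let $s_ja_f$ be the geodesic bounding $I_j$, with $s_j\in K$. By (P4) we can choose $\sigma_j\in K$ so that the geodesics $\sigma_ja_{f^{-1}}$ cross $\ell$ and lie in distinct $C$-orbits. Set
$$g_j=s_jf^n\sigma_j^{-1}\in Kf^n.$$
By (P1), as $n\to\infty$:

- $g_j\ell$ converges to the geodesic bounding $I_j$;
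- $g_j^{-1}$ converges to an endpoint $y_j$ of $\sigma_ja_{f^{-1}}$, locally uniformly on $\mathbb S\setminus\overline{I_j}$.

By (P2), the points $y_j$ lie in distinct $C$-orbits and in the closure of no $f^{-1}$-arc.

For $j>M$ we define $g_j^{-1}\in Kf^{-n}$ by the same recipe, with $f^{-1}$ and $J_j$ in place of $f$ and $I_j$. Then $g_j^{-1}\ell$ converges to the geodesic bounding $J_j$, and $g_j$ converges on $\mathbb S\setminus\overline{J_j}$ to a point $x_j\in O$. The points $x_j$ lie in distinct $C$-orbits and in the closure of no $f$-arc.

Thicken the sets $\overline{I_j}$ for $j\le M$, and $\{x_j\}$ for $j>M$, to closed arcs $D_1,\dots,D_{M'}\subset O$ whose $C$-translates are pairwise disjoint. Likewise thicken the sets $\{y_j\}$ and $\overline{J_j}$ to closed arcs $E_1,\dots,E_{M'}\subset O$ whose $C$-translates are pairwise disjoint. For large $n$ and every $j$ we have the two equivalent inclusions
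$$g_j(\mathbb S\setminus E_j)\subset D_j,\qquad g_j^{-1}(\mathbb S\setminus D_j)\subset E_j.\tag{1}$$

For $j\le M$, the set $\overline{I_j}\setminus U_f$ is a compact subset of $I_j$, and similarly for the $J_j$. So for large $n$ we also have:

$(\ast)$ Each point of $O\setminus U_f$ lies in an open arc of $O$ bounded by some $cg_j\ell$ with $c\in C$. Each point of $O\setminus U_{f^{-1}}$ lies in an open arc of $O$ bounded by some $cg_j^{-1}\ell$ with $c\in C$.

*Disjointness.* Put $g=g_1$. Let $A<K$ be generated by $C$, $gCg^{-1}$ and the elements $g_jg^{-1}$. Consider the graph whose vertices are the geodesics of $A\ell\cup Ag\ell$, with an edge from $\alpha\ell$ to $\alpha g_j\ell$ for every $\alpha\in A$ and every $j$. It is connected by the definition of $A$.

A nontrivial path without backtracking which starts at $\ell$ ends at a geodesic
$$c_0\,g_{j_1}\,c_1\,g_{j_2}^{-1}\,c_2\,g_{j_3}\cdots g_{j_k}^{\pm1}\ell,\qquad c_i\in C,\quad(c_i,j_{i+1})\neq(1,j_i).$$
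Applying (1) from right to left shows that both endpoints of this geodesic lie in $c_0D_{j_1}$. So it is disjoint from $\ell$. The same argument applies to paths starting at $g\ell$. Hence the geodesics of $A\ell\cup Ag\ell$ are pairwise disjoint.

*The cover.* These geodesics project to two disjoint simple closed curves in $\mathbb H^2/A$. By Scott's theorem (item 4 of Section 2), these curves embed in $\mathbb H^2/K'$ for some finite index subgroup $K'\supset A$. This gives the first property.

Distinct members of $\mathcal L$ are axes of elements of $K$, so they share no endpoint. Moreover $\mathcal L$ contains all the geodesics $cg_j\ell$ and $gcg_j^{-1}\ell$. If $\mu\in\mathcal L\setminus\{\ell\}$ has an endpoint outside $U_f$, then by $(\ast)$ some $cg_j\ell$ separates it from $\ell$. This is the second property, and the third follows in the same way. $\Box$

## 5. A quasiconvex wall

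We now prove Theorem 2. Fix $n$ large enough that Proposition 9 applies to every $f_i$, and denote its output by $g_i$, $K_i'$ and $\mathcal L_i$. Put $\Phi_n=\langle\varphi_1^n,\dots,\varphi_r^n\rangle$ and $G_n=p^{-1}(\Phi_n)$. By Proposition 4, it suffices to find a quasiconvex codimension one subgroup of $G_n$.

Let $T$ be the Cayley tree of $\Phi_n$, and let $e_i$ be the edge from $1$ to $\varphi_i^n$. The edge joining $v$ to $v\,p(d)^n$ is said to have *direction $d$ at $v$*.

A *side* is one of the two open arcs of $\mathbb S$ bounded by a geodesic $h\ell$, with $h\in G_n$. Such a side $I$ has a well-defined *level* $p(h)\in\Phi_n$ and *coset* $[I]=hC$.

Each component $R$ of $\mathbb H^2\setminus\bigcup\mathcal L_i$ determines a set of pairwise disjoint sides, namely the arcs cut off by its boundary geodesics and facing away from $R$. We call this set a *model piece over $e_i$*. A *piece* over the edge $he_i$, for $h\in G_n$, is the image under $h$ of a model piece over $e_i$. The levels of the sides of a piece are endpoints of the underlying edge. Pieces have two properties.

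**(A)** *A side of level $v$ belongs to exactly one piece over each edge at $v$.*

By equivariance, it suffices to consider the edge $e_i$ and a side bounded by $\ell$ or by $g_i\ell$. Such a side lies in exactly one model piece. The pieces over $e_i$ are the $K$-translates of the model pieces. If the translate by $s\in K$ contains our side, then $s^{-1}\ell\in K_i'\ell$ or $s^{-1}g_i\ell\in K_i'g_i\ell$. Since $K_i'$ contains $C$ and $g_iCg_i^{-1}$, we get $s\in K_i'$. So this translate is itself a model piece.

**(B)** *Let $I\neq I'$ belong to a piece over an edge $e$, with $[I]=hC$ and $[I']=h'C$. Let $d$ and $d'$ be the directions of $e$ at the levels of $I$ and $I'$. Then $h'(\overline G\setminus V_{d'})\subset hV_d$.*

Indeed, Proposition 9 and equivariance give $h^{-1}h'\partial\ell\subset U_d$ and $h'^{-1}h\,\partial\ell\subset U_{d'}$. Lemma 8 then applies.

Consider the equivalence relation on sides generated by membership in a common piece. Fix a side $I_*$ bounded by $\ell$. Let $\mathcal W$ be its class, and let $W$ be the stabilizer of $\mathcal W$ in $G_n$. Put
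$$\Theta=\bigcup_{I\in\mathcal W}[I].$$
An element $h\in G_n$ lies in $\Theta$ exactly when it sends one of the two sides of $\ell$ into $\mathcal W$. Thus $\Theta$ is the union of $W$ and at most one other coset $Wh$.

**Proposition 10.** *The group $W$ is quasiconvex in $G$ and in $G_n$. Moreover $[I]\subset V$ for every $I\in\mathcal W\setminus\{I_*\}$.*

*Proof.* Join two sides of $\mathcal W$ by a shortest chain $I_0,\dots,I_k$ in which $I_{j-1}$ and $I_j$ lie in a common piece $\Pi_j$. Write $[I_j]=h_jC$. Let $d_j^-$ and $d_j^+$ be the directions, at the level of $I_j$, of the edges under $\Pi_j$ and $\Pi_{j+1}$.

Minimality gives $\Pi_j\neq\Pi_{j+1}$, so $d_j^-\neq d_j^+$ by (A). The sets $C$ and $V_{d^+_{j+1}}$ are disjoint from $V_{d^-_{j+1}}$. So (B) shows that $h_{j+1}C$ and $h_{j+1}V_{d^+_{j+1}}$ are contained in $h_jV_{d_j^+}$. By induction and symmetry,
$$[I_k]\subset h_jV_{d_j^+}\quad(j<k),\qquad[I_0]\subset h_jV_{d_j^-}\quad(j>0).\tag{2}$$
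Taking $I_0=I_*$ and $j=0$ proves the second assertion.

For a piece $\Pi$, put $\Theta_\Pi=\bigcup_{I\in\Pi}[I]$. Suppose that $\Pi$ is a model piece coming from a region $R$. The stabilizer of $R$ in $K_i'$ is the fundamental group of a compact surface with nonempty boundary, and it has finitely many orbits on $\Theta_\Pi$. By item 3 of Section 2, $\Theta_\Pi$ is quasiconvex in $G$. There are finitely many $G_n$-orbits of pieces, so the sets $\Theta_\Pi$ are uniformly quasiconvex.

Now take a geodesic of $G$ from a point of $[I_0]$ to a point of $[I_k]$. By (2) and Lemma 8, it contains for each $j$ a point $z_j$ within distance $\delta$ of $[I_j]$; we take its endpoints for $z_0$ and $z_k$. The subsegments $[z_{j-1},z_j]$ cover the geodesic, and each stays uniformly close to $\Theta_{\Pi_j}\subset\Theta$.

So $\Theta$ is quasiconvex in $G$, and hence so is $W$. Being undistorted in $G$, the group $W$ is undistorted in the hyperbolic group $G_n$, and thus quasiconvex in it. $\Box$

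**Proposition 11.** *A subgroup of index at most $2$ in $W$ has codimension one in $G_n$.*

*Proof.* We count crossings of the wall modulo $2$. Since $G_n$ acts naturally on $\mathbb S$ rather than on $\mathbb H^2$, we use triples of points as observers.

Let $\mathcal T$ be the $G$-invariant set of triples of distinct points of $\mathbb S$, none of which is the endpoint of an axis of $K$. For a side $I$ and $\tau\in\mathcal T$, set $1_I(\tau)=1$ if $I$ contains at least two points of $\tau$, and $1_I(\tau)=0$ otherwise. For a piece $\Pi$, put
$$\varepsilon_\Pi(\tau)=1+\sum_{I\in\Pi}1_I(\tau)\in\mathbb Z/2.$$
At most one term of this sum is nonzero, since the sides of $\Pi$ are disjoint.

The center of an ideal triangle is within distance $1$ of each of its edges. This has two consequences.

- If $1_I(\tau)\neq1_I(\tau')$, the geodesic bounding $I$ passes within distance $1$ of the segment joining the centers of $\tau$ and $\tau'$. The geodesics of a given level are the lifts of one closed geodesic of $S$. So this happens for only finitely many sides of that level.
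- If $\Pi$ lies over $e_i$ and $\varepsilon_\Pi(\tau)=1$, the corresponding region passes within distance $1$ of the center of $\tau$. The $K$-translates of the model regions form a locally finite family. So this happens for only finitely many pieces over $e_i$, and by equivariance over any given edge.

For a vertex $v$ and an edge $e$ of $T$, we may therefore define the following sums in $\mathbb Z/2$:
$$\omega_v(\tau,\tau')=\sum_{\substack{I\in\mathcal W\\ \text{of level }v}}\big(1_I(\tau)+1_I(\tau')\big),\qquad u_e(\tau)=\sum_{\substack{\Pi\subset\mathcal W\\ \text{over }e}}\varepsilon_\Pi(\tau).$$
Suppose that $e$ joins $v$ to $v'$. By (A), the pieces over $e$ contained in $\mathcal W$ partition the sides of $\mathcal W$ of levels $v$ and $v'$. Hence
$$\omega_v(\tau,\tau')+\omega_{v'}(\tau,\tau')=u_e(\tau)+u_e(\tau').$$
Each $\omega_v$ is additive along sequences of triples, and $T$ is a tree. So there is a function $\eta:\Phi_n\times\mathcal T\to\mathbb Z/2$, unique up to a constant, satisfying
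$$\eta(v,\tau)+\eta(v,\tau')=\omega_v(\tau,\tau'),\qquad\eta(v,\tau)+\eta(v',\tau)=u_e(\tau).$$
By uniqueness, each element of $W$ changes $\eta$ by a constant. Thus $\eta$ is invariant under a subgroup $W_0<W$ of index at most $2$.

Choose $\tau_0\in\mathcal T$ with center on the axis of $b$. Define a $W_0$-invariant function on $G_n$ by
$$\theta(h)=\eta(p(h),h\tau_0).$$
We check that $\theta^{-1}(1)$ satisfies the two conditions in the definition of codimension one.

Generate $G_n$ by the $f_i^n$ and finitely many elements of $K$. Suppose that $\theta(h)\neq\theta(ht)$ for one of these generators $t$. Then the class $h^{-1}\mathcal W$ contains either a side $I$ of level $p(t)$ with $1_I(\tau_0)\neq1_I(t\tau_0)$, or a piece $\Pi$ over some $e_i$ with $\varepsilon_\Pi(\tau_0)=1$. There are finitely many such sides and pieces. So there are finitely many possibilities for $h^{-1}\mathcal W$, that is, for the coset $Wh$. This is the first condition.

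Next,
$$\theta(b^k)+\theta(b^{-k})=\omega_1(b^k\tau_0,b^{-k}\tau_0).$$
For large $k$, the side $I_*$ contributes $1$ to this sum, because $\ell$ separates the fixed points of $b$. Any other contributing side $I\in\mathcal W$ would be bounded by a geodesic passing within distance $1$ of the axis of $b$, so $[I]$ would meet $B$. This is impossible, since $[I]\subset V$ by Proposition 10. Hence $\theta(b^k)\neq\theta(b^{-k})$ for large $k$.

Finally, $W\subset\Theta\subset C\cup V$, and the fixed points of $b$ in $\partial G$ lie outside the closure of $C\cup V$. So the distance from $b^{\pm k}$ to $W$ tends to infinity, in $G$ and therefore in $G_n$. Both values of $\theta$ are thus taken arbitrarily far from $W_0$. This is the second condition. $\Box$

By Propositions 10 and 11, the group $W_0$ is a quasiconvex codimension one subgroup of $G_n$. Proposition 4 shows that $G_n$ is virtually special. This proves Theorem 2, and with it the Main Theorem.

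We end by pointing out two limitations. The hypothesis ${\rm vb}_1>0$ is used to obtain either a character or a fibration, so we prove nothing about lattices of ${\rm PU}(2,1)$ for which it might fail. Also, passing to powers is essential to our construction of the wall, and Mj's question for an arbitrary hyperbolic surface-by-free group is not settled here.
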